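\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\OO}{{\mathcal O}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\ch}{\operatorname{CH}}
\newcommand{\pic}{\operatorname{Pic}}
\newcommand{\ob}{\operatorname{Ob}}

\begin{document}

\title[One-cycles on Fano complete intersections]
{Finite generation of one-cycles on Fano complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

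\maketitle

Let $X$ be a smooth projective variety over a finite field $k$ of
characteristic $p$. A conjecture going back to Bass predicts that the
Chow groups of $X$ are finitely generated; see \cite{kahn}. For
divisors this is classical, and for zero cycles it is proved in
\cite{ks}.

The group $\ch_1(X)$ of one-cycles is of special arithmetic interest.
Suppose that $X$ maps onto a curve with function field $K$. Then
$\ch_0(X_K)$ is the quotient of $\ch_1(X)$ by the curves in the
fibers, so the conjecture contains a Mordell--Weil theorem for zero
cycles on $X_K$. If $X_K$ is rationally connected, the subgroup
$A_0(X_K)$ of classes of degree zero is torsion, and it should
therefore be finite.

For rational surfaces such finiteness theorems are due to
\cite{bloch, ct}. They use $K_2$, and apply to cycles of
codimension 2. In higher dimensions, much is known about one-cycles on
separably rationally connected (SRC) varieties. Over $\bar k$ they are
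generated by rational curves, and by lines on complete intersections
of index at least 2 \cite{tz}. Algebraic equivalence descends from
$\bar k$ to $k$ \cite{kt}. For $\ell\neq p$, the $\ell$-adic cycle map
is surjective and the $\ell$-primary Griffiths group over $\bar k$ is
zero \cite{tx}. None of these results bounds the kernel of
$\ch_1(X)\to \ch_1(X_{\bar k})$.

Here we prove the conjecture, including its $p$-part, for one-cycles
on the following varieties of arbitrary dimension.

\begin{defn}\label{ci.defn}
Let $B$ be a smooth, projective, geometrically connected curve over
$k$ with function field $K$. Let $E$ be a vector bundle of rank $n+1$
on $B$ and $\PP(E)$ the bundle of lines in $E$. A {\it regular family
of complete intersections} is a subscheme $X\subset\PP(E)$, defined by
$c$ equations
$$
F_i\in H^0(B,\operatorname{Sym}^{d_i}E^*\otimes N_i),\qquad
N_i\in\pic(B),\quad d_i\geq 2,
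$$
such that $X$ is smooth over $k$ and $X_K$ is smooth over $K$ of
dimension $n-c$. The closed fibers of $f:X\to B$ may be singular. The
{\it index} of the family is $\iota:=n+1-\sum d_i$.
\end{defn}

\begin{thm}\label{main.thm}
Let $X\to B$ be a regular family of complete intersections of index
$\iota\geq 2$ over a finite field. Assume that $X_K$ is SRC of
dimension at least 3. Then
\begin{enumerate}
\item $\ch_1(X)$ is finitely generated and $A_0(X_K)$ is finite.
\item $X_K$ has a zero cycle of degree 1.
\item If $\iota\geq 4$, then $\deg:\ch_0(X_K)\to\Z$ is an isomorphism.
\end{enumerate}
\end{thm}

The case of a constant family gives:

\begin{thm}\label{abs.thm}
Let $Y\subset\PP^n$ be a smooth SRC complete intersection of dimension
at least 3 and index $\iota\geq 2$ over a finite field. Then
$\ch_1(Y)$ is finitely generated. If $\iota\geq 4$, then
$\deg:\ch_1(Y)\to\Z$ is an isomorphism.
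\end{thm}

By \cite{stz}, the SRC assumption holds automatically in both theorems
if $p>\max d_i$.

\begin{exmp}
Let $F,G$ be forms of degree $2\leq d<p$ on $\PP^n_k$, $n\geq 4$.
Assume that $(F=G=0)$ is smooth of codimension 2 and that
$X_K=(F+tG=0)$ is smooth over $K=k(t)$. Then $A_0(X_K)$ is finite for
$d\leq n-1$ and zero for $d\leq n-3$. This covers pencils of cubic
threefolds. Zero cycles of degree 1 on the corresponding cubic
surfaces were studied in \cite{ctsd}.
\end{exmp}

\begin{rem}
I do not prove the conjecture for all SRC varieties. The argument needs
a line through every point, which excludes index 1. It also needs a
smooth total space, and not every smooth complete intersection over $K$
has a model as in (\ref{ci.defn}).
\end{rem}

The proof studies homomorphisms $\chi:\ch_1(X)\to\Z/\ell$. By class
field theory, $\chi$ defines an \'etale cover of any smooth variety
that parametrizes curves in $X$. In Section 1 we use combs to define
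this cover over singular parameter spaces as well. The count of
equations and unknowns of Tsen and Lang \cite{lang} then puts any two
sections of $X$ over a given curve into a connected space that has no
nontrivial geometric $\Z/\ell$-covers. It follows that $\chi$ has the
same value on both. Such a count was used in \cite{tz} to break
rational curves into lines over $\bar k$.

\section{Combs and \'etale covers}

\begin{say}[Conventions]
Fix a prime $\ell$, possibly equal to $p$, and set $\Lambda=\Z/\ell$.
A {\it character} is a homomorphism $\chi:\ch_1(X)\to\Lambda$. If $C$
is a proper curve over a finite extension $k'/k$ and $g:C\to X$ is a
morphism, we write $\chi(C)$ or $\chi(g)$ for $\chi(g_*[C])$.

A {\it base} is a stack $S=[H/GL_N]$ with $H$ quasi-projective over
$k$. Stable maps of given genus and degree to a projective scheme form
a proper base \cite{ao}. Nilpotents on a base play no role and are
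ignored. A {\it family of curves} is a flat projective family $C\to S$
of curves together with a morphism $C\to X$.

Torsors are $\Lambda$-torsors in the \'etale topology. For
$\tau\in H^1(S,\Lambda)$ and $s\in S(k')$, let $\tau(s)\in\Lambda$ be
the value of $s^*\tau$ on the Frobenius of $k'$. A class is
{\it constant} if it comes from the ground field. If $S$ is proper,
then $H^1(S,\Lambda)$ is finite.
\end{say}

\begin{say}[Descent of torsors]\label{descent}
Let $q:S'\to S$ be surjective and $T$ a torsor on $S'$. We use two
standard facts.

(1) Assume that $q$ is smooth with geometrically connected fibers. Then
$q^*$ is fully faithful on torsors, and $T$ descends to $S$ if it is
trivial on the fibers over all $\bar k$-points. The descended torsor is
the space of connected components of the fibers of $T\to S$; see
\cite{rom}.

(2) Assume that $q$ is proper. Let $R$ be proper over $S$, possibly
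empty, with $S$-morphisms $p_1,p_2:R\to S'$ and an isomorphism
$\theta:p_1^*T\to p_2^*T$. Call a section $\sigma$ of $T$
{\it invariant} if $\theta(p_1^*\sigma)=p_2^*\sigma$. Suppose that on
the fiber over every $\bar k$-point the invariant sections form
exactly one $\Lambda$-orbit. Then the sheaf of invariant sections is a
torsor on $S$ whose pull-back is $T$. Indeed, a section on a fiber
extends over an \'etale neighborhood by proper base change
\cite{olsson}. The locus in $R$ where invariance fails is closed, so it
disappears after shrinking the neighborhood.
\end{say}

\begin{lem}\label{cft.lem}
Let $\chi$ be a character and $C\to S$ a family of curves over a smooth
base. There is a unique $\tau_S\in H^1(S,\Lambda)$ such that
$\tau_S(s)=\chi(C_s)$ for every point $s$ over a finite field.
\end{lem}

Proof. Uniqueness is Chebotarev's theorem. Let first $S$ be a connected
scheme. Its tame class group is the cokernel of
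$$
\bigoplus_D k(D)^*\to Z_0(S)\oplus
\bigoplus_D\bigoplus_{v} k(D)_v^*/(1+{\mathfrak m}_v),
$$
where $D\subset S$ runs through the integral curves and $v$ through the
places of $k(D)$ with no center on $D$. By class field theory
(\cite{wiesend}, \cite[\S 8]{kesc}), every homomorphism from this group
to $\Lambda$ is given on $Z_0(S)$ by the Frobenius values of a class in
$H^1(S,\Lambda)$.

Let $\bar D$ be the smooth projective model of $D$. The closure of our
family in $\bar D\times X$ defines a homomorphism
$\pic(\bar D)\to\ch_1(X)$, written $v\mapsto [C_v]$. Send a closed
point $s$ to $\chi(C_s)$ and $a\in k(D)_v^*$ to $v(a)\chi([C_v])$. This
kills $k(D)^*$, and we get $\tau_S$.

If $S=[H/GL_N]$, then $\tau_H$ is constant on the fibers of $H\to S$
by uniqueness, so it descends by (\ref{descent}.1).\qed

\medskip

In particular, over a smooth base, any linear relation between the
cycles of several families also holds between their classes $\tau$.

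\begin{say}[Obstructions]\label{obs.say}
We need the comb construction of \cite{ghs}, in the dual form given in
\cite{kol04}, for maps that are not embeddings.

Let $g:C\to X$ be a morphism from a nodal curve. Let $Z\subset C$ be
empty or a smooth point, and set
$$
\ob(C,Z):=\ker\bigl[H^0(g^*\Omega_X\otimes\omega_C(Z))\to
H^0(\Omega_C\otimes\omega_C(Z))\bigr].
$$
This is dual to the obstruction space for deforming $(C,Z,g)$ with
$g(Z)$ fixed. Call $g$ {\it unobstructed} if $\ob(C,\emptyset)=0$.
Unobstructed stable maps form a smooth stack $\cU$. If $\ob(C,z)=0$,
then evaluation at the marked point is a smooth morphism near
$(C,z,g)$.

Let $h:(A,a)\to X$ satisfy $\ob(A,a)=0$, and let $\xi$ be its tangent
vector at $a$. Attach $A$ to a smooth point $z\in C\setminus Z$ with
$g(z)=h(a)$. We claim that
\begin{equation}\label{ob.eq}
\ob(C\cup A,Z)\subset
\{\eta\in\ob(C,Z):\langle\eta(z),\xi\rangle=0\}.\tag{$*$}
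\end{equation}
An element $\eta$ of the left side vanishes on $A$. Write the node as
$uv=0$, where $u$ is a parameter on $C$. Then
$\eta=u\,\eta_1(u)\otimes du/u$, so $\eta|_C$ has no pole at $z$. The
image of $u\,\eta_1$ in $\Omega_{C\cup A}$ is
$$
u\langle\eta_1,\partial_ug\rangle\,du+
\langle\eta_1(0),\xi\rangle\,u\,dv.
$$
Since $u\,dv$ spans the torsion of $\Omega_{C\cup A}$ at the node, both
terms vanish. This proves (\ref{ob.eq}).
\end{say}

Rational curves in $X$ may all lie in fibers, so, as in \cite{kt}, we
allow teeth of higher genus.

\begin{lem}\label{teeth.lem}
Let $X$ be a smooth, projective, geometrically connected variety of
dimension at least 2 over a finite field. Assume that $X$ is SRC, or
that it maps to a curve $B$ with smooth SRC generic fiber. Then there is
a family of pointed stable maps $(A_w,a_w)\to X$, over a smooth variety
$W$, such that
\begin{enumerate}
\item the evaluation $W\to X$ is smooth and surjective with
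geometrically irreducible fibers,
\item $\ob(A_w,a_w)=0$ for every $w$, and
\item for every geometric point $x$, the tangent directions at $a_w$,
for $w\in W_x$, are dense in $\PP(T_xX)$.
\end{enumerate}
\end{lem}

Proof. In the first case let $B$ be a point. Consider very free rational
curves in the fiber of $X\to B$ through the generic point of $X$. As in
\cite{kol99}, take one defined over a separable extension of $k(X)$ and
attach its conjugates to a contracted line. This gives a smooth rational
point of the space of stable maps through the generic point. The
component containing it is geometrically irreducible, and its general
member is very free. Spreading out, we get a dense open $X^0\subset X$
and a smooth family $W^0\to X^0$ of pointed very free curves in the
fibers, with every $W^0_x$ geometrically irreducible. Their tangent
directions are dense among the vertical ones. They satisfy (2) because
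$T_X$ is nef on them.

Let $\cA^0\to X$ parametrize the equations of pointed smooth complete
intersection curves $(A,a)$ in $X$, of a fixed large multidegree, that
meet $X^0$. If $B$ is a curve, we also require that $A\to B$ be
generically \'etale. Then $\cA^0$ is open in a vector bundle over $X$ and
meets every fiber. A nonzero $\eta\in\ob(A,a)$ kills $T_A$, so at a
general point it does not kill all vertical vectors. By (\ref{ob.eq}),
attaching a general member of $W^0$ at a general point of $A$ lowers
$\dim\ob$, as long as this is positive.

Choose $M\geq\dim\ob(A,a)$ for all $(A,a)$. Let $W$ parametrize the
curves $(A,a)$ with $M$ members of $W^0$ attached at distinct points
other than $a$, subject to the open condition (2).\qed

\medskip

We call the curves $A_w$ {\it teeth}.

\begin{prop}\label{tau.prop}
Let $X$ be as in (\ref{teeth.lem}) and let $\chi$ be a character. To
every family $C\to S$ of connected nodal curves, over any base, one can
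assign a class $\tau_S=\tau(C)\in H^1(S,\Lambda)$ such that
\begin{enumerate}
\item $\tau_S$ commutes with base change and is additive in $\chi$,
\item $\tau_S(s)=\chi(C_s)$ for every point $s$ over a finite field, and
\item $\tau(C)=\tau(C_1)+\tau(C_2)$ if $C$ is obtained by gluing
families $C_1$ and $C_2$ along one section of the smooth locus of each.
\end{enumerate}
\end{prop}

Proof. Choose a relatively ample line bundle $H$ on $C$. Let $S'\to S$
parametrize the unordered sets of distinct teeth, attached at distinct
smooth points of $C_s$, such that
\begin{itemize}
\item each geometric irreducible component $D$ of $C_s$ carries exactly
$\deg H|_D$ teeth, and
\item the resulting curve $C'_s$ is unobstructed.
\end{itemize}
Both conditions are open, so $S'\to S$ is smooth. Replace $H$ by a large
power. Then $C'_s$ is stable, and (\ref{ob.eq}) and (\ref{teeth.lem}.3)
show that $S'\to S$ is surjective. Each geometric fiber is open in a
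product of symmetric powers of irreducible varieties, hence irreducible.

The curves $C'$ define a morphism from $S'$ to the smooth stack $\cU$,
and the teeth alone define a morphism to the smooth variety of unordered
sets of distinct points of $W$. By (\ref{cft.lem}) we get two classes on
$S'$. Let $\tau'$ be their difference. Its value at a point over $s$ is
$\chi(C_s)$. By Chebotarev's theorem, $\tau'$ is constant on the fibers
of $S'\to S$. Thus it comes from a unique class $\tau_S$ by
(\ref{descent}.1), and (2) holds.

The unobstructed curves with a further set of teeth form a smooth stack,
by (\ref{teeth.lem}.1), and they remain unobstructed. So, by
(\ref{cft.lem}), attaching further teeth does not change $\tau'$. Given
two choices of $H$, attach both sets of teeth and use
(\ref{descent}.1). We see that $\tau_S$ does not depend on $H$, and (1)
follows.

For (3), let $z_i\subset C_i$ be the sections. For large $H$ we can
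shrink $S'$, keeping it surjective over $S$, so that
$\ob(C'_i,z_i)=0$ for $i=1,2$. Pairs of pointed stable maps with this
property, whose marked points have the same image, form a smooth stack.
There (3) holds by (\ref{cft.lem}). The classes of the teeth add up for
the same reason.\qed

\medskip

If $\chi$ is the degree with respect to a line bundle, the construction
shows that $\tau_S$ is the constant class given by the degree of the
curves.

\section{Spaces of sections}

The first two lemmas are over $\bar k$. For $Z=\emptyset$, the next one
is a well known form of the Lefschetz theorem; compare \cite{lyu}. The
equations need not form a regular sequence.

\begin{lem}\label{lef.lem}
Let $Y\subset\PP^N$ be defined by $r$ equations and let $Z\subset Y$ be
a finite set. Assume that $N-r\geq 3$, or that $N-r\geq 2$ and
$Z=\emptyset$. Then $Y\setminus Z$ is connected and
$H^1(Y\setminus Z,\Lambda)=0$.
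\end{lem}

Proof. If $D$ is a hypersurface, then
$H^i_c(\PP^N\setminus D,\Lambda)=0$ for $i<N$. For $\ell\neq p$ this is
the dual of Artin vanishing. For $\ell=p$ it follows from the
Artin--Schreier sequence for $\OO(-D)$. Since $\PP^N\setminus Y$ is a
union of at most $r$ such open sets, the Mayer--Vietoris spectral
sequence gives $H^i_c(\PP^N\setminus Y,\Lambda)=0$ for $i\leq N-r$.
Hence $H^i(\PP^N,\Lambda)\cong H^i(Y,\Lambda)$ for $i<N-r$. This settles
the case $Z=\emptyset$.

In general, let $T\to Y\setminus Z$ be a finite \'etale cover. Pick a
point in each nonempty intersection of two irreducible components of
$T$. Let $D$ be a general hypersurface of large degree through the
images of these points. It misses $Z$, and its preimage in each
irreducible component of $T$ is irreducible by Bertini's theorem
\cite[6.3]{jou}. So $T$ and $T|_{Y\cap D}$ have the same number of
connected components. Apply the first case to $Y\cap D$.\qed

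\begin{lem}\label{cone.lem}
Let $\Gm$ act on $\A^N$ with positive weights $w_i$. Let $V\subset\A^N$
be defined by $r\leq N-4$ weighted homogeneous equations, and let
$0\in Z\subset V$ be a closed invariant subset of dimension at most 1.
Then $V\setminus Z$ is connected, and a torsor on $V\setminus Z$ is
trivial if its pull-back by every orbit map $\Gm\to V\setminus Z$ is
trivial.
\end{lem}

Proof. Let $V_1,Z_1$ be the preimages of $V,Z$ under
$(y_i)\mapsto(y_i^{w_i})$. These are ordinary cones, and (\ref{lef.lem})
applies to their projectivizations. Thus $V_1\setminus Z_1$ is
connected and, by (\ref{descent}.1), the torsor becomes trivial on it.
The group $\prod\mu_{w_i}(\bar k)$ acts on the sections through a
homomorphism to $\Lambda$. This is zero, since the $i$th factor fixes
the nonempty set $(y_i=0)\cap(V_1\setminus Z_1)$. The group is
transitive on the fibers of $V_1\to V$, so the sections descend.\qed

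\medskip

From now on, $X\to B$ is as in (\ref{main.thm}).

\begin{say}[Tails]\label{tails.say}
For a point $x\in X$ and $m\geq 1$, let $M_m(x)$ be the stack of
one-pointed stable maps of genus 0 and degree $m$ to the fiber of $f$
through $x$ that send the marked point to $x$. We call them
{\it tails}.

The space $M_1(x)$ of lines through $x$ is defined by $\sum d_i$
equations in $\PP^{n-1}$. Since $\iota\geq 2$ it is nonempty, and
therefore so is every $M_m(x)$. Let $\cL\to X$ be the space of all
pointed lines in the fibers of $f$. If $\iota\geq 4$, then
(\ref{lef.lem}) applies to $M_1(x)$, and (\ref{descent}.2) gives
$H^1(\cL,\Lambda)=H^1(X,\Lambda)$.
\end{say}

\begin{say}[Contracting the tails]\label{PQ.say}
Let $C$ be a smooth, projective, geometrically connected curve over an
extension of $k$, let $\pi:C\to B$ be a morphism, and let $L$ be a line
bundle on $C$. Let $Q$ be the projectivization of
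$$
\{x\in H^0(C,\pi^*E\otimes L): F_i(x)=0 \text{ for all } i\}.
$$
It is defined by $r=\sum h^0(L^{d_i}\otimes\pi^*N_i)$ equations in a
projective space of dimension $N=h^0(\pi^*E\otimes L)-1$. For
$\deg L\gg0$, Riemann--Roch gives $N-r=\iota\deg L+\text{const}$. Thus,
by (\ref{lef.lem}),
\begin{equation}\label{Q.eq}
Q_{\bar k}\text{ is connected and } H^1(Q_{\bar k},\Lambda)=0
\quad\text{for }\deg L\gg 0.\tag{$**$}
\end{equation}
A geometric point of $Q$ is the same as a $B$-morphism $g:C\to X$ and an
effective divisor $D=\sum m_jc_j$ such that $g^*\OO(1)(D)\cong L$.

Next consider stable maps $C'\to X\times_BC$, where $C'$ has the same
genus as $C$ and degree 1 over $C$. Such a map consists of a
$B$-morphism $g:C\to X$ with tails of degrees $m_j$ attached at distinct
points $c_j$. Let $P$ be the proper stack of those for which
$g^*\OO(1)(\sum m_jc_j)\cong L$. There is a morphism
$$
\rho:P\to Q,\qquad\text{with fibers}\quad
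\rho^{-1}(g,D)=\prod_j M_{m_j}(g(c_j)).
$$
This is the contraction of \cite{giv, pr}. To construct it in any
characteristic, take a family $\gamma:C'\to C\times S$. The sheaf
$\gamma_*\OO(1)$ commutes with base change and is locally the cokernel
of an injection $\OO^a\to\OO^{a+1}$. The maximal minors map it to its
determinant. On a geometric fiber its torsion has length $m_j$ at
$c_j$, so the determinant is $g^*\OO(1)(\sum m_jc_j)$. The tautological
section of $\pi^*E\otimes\OO(1)$ now gives the required point of $Q$.
\end{say}

\begin{say}[Parametrized tails]\label{param.say}
Fix $x\in X(\bar k)$ and a vector $v_0$ representing it. Apply
(\ref{PQ.say}) to $C=\PP^1$, $L=\OO(m)$ and the constant map $\pi$ with
value $f(x)$. The points $(g,D)\in Q$ with $\infty\notin D$ and
$g(\infty)=x$ form the affine scheme
$$
V=\{v(u)=v_0u^m+v_1u^{m-1}+\dots+v_m:\ F_i(v(u))=0\text{ for all }i\}.
$$
It is defined by $m\sum d_i$ equations in $\A^{m(n+1)}$. They are
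homogeneous if $v_j$ has weight $j$, and the number of variables exceeds
the number of equations by $m\iota$. Set
$$
Z:=\{v_0(u-a)^m: a\in\A^1\},\qquad \cE:=\rho^{-1}(V\setminus Z).
$$
A point of $\cE$ is a tail in $M_m(x)$, together with an isomorphism
from the component containing the marked point to $(\PP^1,\infty)$. So
$\cE\to M_m(x)$ is a principal bundle under the affine group of $\A^1$.
On the other hand, $\cE\to V\setminus Z$ is proper, and its fibers are
products of spaces $M_{m_j}(x_j)$ with every $m_j<m$.
\end{say}

\section{Exchanging lines}

We would like to descend $\tau_P$ to $Q$. The difficulty for
$\iota=2,3$ is that $M_1(x)$ can be disconnected or have nontrivial
covers. To deal with this, we join the lines through $x$ inside a larger
family.

\begin{say}[Hooks]\label{hooks.say}
Let $\cA$ be the closure, in the stack of one-pointed stable maps, of
the curves parametrized by $\cA^0$ in the proof of (\ref{teeth.lem}).
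Both $\cA$ and its universal curve are geometrically irreducible, and
their evaluation maps to $X$ and $X\times X$ have geometrically
irreducible generic fibers. By Zariski's connectedness theorem, all
geometric fibers of these two maps are connected.

A {\it hook} is a line from $\cL$ and a curve from $\cA$, glued at their
marked points, with a new marked point anywhere on the union. More
precisely, the stack $\cH$ of hooks is the universal curve over
$\cL\times_X\cA$. It is proper and carries a family of one-pointed
stable maps.

We claim that the geometric fibers $\cH_x$ of the evaluation $\cH\to X$
are connected. Since $n-c\geq 3$ and $\iota\geq 2$, the scheme of lines
in each geometric fiber of $f$ is connected \cite[2.1]{dm}. So
$\cL_{\bar k}$ is connected. The part of $\cH_x$ where the new point is
on the curve from $\cA$ maps onto $\cL_{\bar k}$ with connected fibers,
hence it is connected. Any other point of $\cH_x$ is joined to this part
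by moving the gluing point along the line to $x$.
\end{say}

For the rest of this section, assume that $\pi:C\to B$ is finite and that
$\chi$ satisfies one of the following two conditions.
\begin{itemize}
\item[(I)] $\iota\geq 4$ and $\tau_{\cL}=0$.
\item[(II)] $\iota\geq 2$, $\tau_{\cA}=0$ and $\tau_{\cH}=0$.
\end{itemize}

\begin{say}[The torsor on $P$]\label{exch.say}
We define $T$, $R$ and $\theta$ as in (\ref{descent}.2). In case (I), let
$T$ be a torsor of class $\tau_P$ and let $R$ be empty.

Now assume (II). A {\it leaf} of a curve in $P$ is a component that maps
isomorphically to a line in a fiber of $f$ and meets the rest of the
curve in one point. Let $R$ parametrize the curves in $P$ with a chosen
leaf and a second line through the point where the leaf is attached. It
is proper over $Q$. The map $p_1$ keeps the leaf, while $p_2$
{\it exchanges} it for the second line.

Choose an ample line bundle $H$ on $X$ that differs from $\OO(1)$ by a
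pull-back from $B$. Let $P'\to P$ parametrize the ways of attaching
$\deg H|_D$ unordered curves from $\cA^0$, at distinct smooth points, to
each component $D$. As before, $P'\to P$ is smooth with geometrically
irreducible fibers. Each leaf receives exactly one curve and so becomes
a hook. We get a morphism from $P'$ to the stack $\cN$ of all stable maps
to $X$ of some fixed genus and degree. Choose a torsor $T_{\cN}$ of class
$\tau_{\cN}$. Since $\tau_{\cA}=0$, its class is constant on the fibers
of $P'\to P$. So its pull-back to $P'$ descends to a torsor $T$ on $P$.

Consider two curves that differ by an exchange at a point over $x$. Lift
them to $P'$, making the same choices away from the leaf. The lifts
belong to a family, parametrized by $\cH_x$, in which only the hook
varies. By (\ref{tau.prop}.3), $T_{\cN}$ is geometrically trivial on this
family, and $\cH_x$ is connected. This identifies the fibers of $T$ at the
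two curves.

These identifications form an isomorphism $\theta$ over $R$. Indeed, let
$\cN_1$ be the stack of pointed stable maps to which the hook is
attached. By (\ref{descent}.2), the pull-back of $T_{\cN}$ to
$\cN_1\times_X\cH$ descends to $\cN_1$. This gives $\theta$ on the space
of lifts, and it descends to $R$ by (\ref{descent}.1). We have:
\begin{enumerate}
\item $\theta$ is transitive for successive exchanges of one leaf.
\item The identifications for two different leaves commute.
\end{enumerate}
The first is clear. The second holds because $T_{\cN}$ is geometrically
trivial on the connected family $\cH_x\times\cH_y$ in which both hooks
vary.
\end{say}

\begin{prop}\label{desc.prop}
The invariant sections of $T$ form a torsor $T_Q$ on $Q$.
\end{prop}

Proof. We check the condition of (\ref{descent}.2), working over
$\bar k$. Fix a nodal curve $A\to X\times_BC$ and distinct smooth points
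$a_1,\dots,a_s\in A$, with images $x_j\in X$. Assume that attaching tails
of degrees $m_j$ at the $a_j$ gives curves in $P$. We prove:
\begin{itemize}
\item[] On $\prod_j M_{m_j}(x_j)$, the sections of $T$ that are invariant
under exchanges within these tails form exactly one $\Lambda$-orbit.
\end{itemize}
The fibers of $\rho$ are the special case $A=C$. We use induction on
$\max m_j$ and then on $s$. For $s=0$ there is nothing to prove.

Let $s=1$ and write $m=m_1$, $x=x_1$. If $m=1$ and we are in case (II),
then any two points of $M_1(x)$ differ by an exchange, and the assertion
follows from (\ref{exch.say}.1).

Otherwise $m\iota\geq 4$, and we use (\ref{param.say}). By
(\ref{descent}.1), $T$ has the same invariant sections on $M_m(x)$ as on
$\cE$. Exchanges occur only for $m\geq 2$. They do not affect the
parametrized component, so they take place in the fibers of
$\cE\to V\setminus Z$. The induction hypothesis applies to these fibers,
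with the parametrized component added to $A$. Hence the invariant
sections form a torsor on $V\setminus Z$. An orbit map of $\Gm$ lifts to
$\cE$ by rescaling the parameter $u$, and this does not change the curve
in $P$. So the torsor is trivial along the orbit maps. By
(\ref{cone.lem}) it is trivial and $V\setminus Z$ is connected, as
required.

Finally, let $s\geq 2$. Write the product as $S_1\times S_2$, where $S_2$
is the last factor. By the case $s=1$ and (\ref{descent}.2), the
sections invariant in the second variable form a torsor on $S_1$. It is
isomorphic to $T|_{S_1\times\{b\}}$ for any fixed $b\in S_2$. By
induction, $T|_{S_1\times\{b\}}$ has an invariant section, unique up to
$\Lambda$. This extends uniquely to a section $\sigma$ on $S_1\times S_2$
that is invariant in the second variable. Let $y,y'\in S_1$ differ by an
exchange. By (\ref{exch.say}.2), $\theta$ carries $\sigma(y,-)$ to an
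invariant section on $\{y'\}\times S_2$. This agrees with $\sigma(y',-)$
at $b$, hence everywhere. So $\sigma$ is invariant.\qed

\begin{prop}\label{two.prop}
Let $C$ be a smooth projective connected curve, finite over $B$, and let
$g,g':C\to X$ be $B$-morphisms. If $\chi$ satisfies (I) or (II), then
$\chi(g)=\chi(g')$.
\end{prop}

Proof. Let $k'$ be the field of constants of $C$. We may replace it by a
large extension of degree prime to $\ell$. Then $C(k')$ generates
$\pic(C)$, by the Weil bounds for points and for character sums. So there
are effective divisors $D,D'$, supported on $C(k')$, such that
$$
L:=g^*\OO(1)(D)\cong g'^*\OO(1)(D')
$$
and $\deg L$ is as large as we like. By (\ref{Q.eq}) the class of $T_Q$
is constant, so it has the same value at the $k'$-points $(g,D)$ and
$(g',D')$. It is enough to show that its value at $(g,D)$ is $\chi(g)$.

At each point of multiplicity $m$ in $D$, attach $m$ variable lines to
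$C$. If $m>1$, do this through a fixed chain of contracted components
with three special points each. We get a family
$\prod M_1(x_j)\to\rho^{-1}(g,D)$, defined over $k'$. The fiber of $T_Q$
at $(g,D)$ is the set of geometric invariant sections on this family,
with its Galois action.

In case (I) the family is geometrically connected. By
(\ref{tau.prop}.3), the class of $T$ on it is the constant $\chi(g)$, and
we are done.

In case (II), let $S$ be the space of choices that $P'$ makes on the
component $C$. Then $S\times\prod\cH_{x_j}$ is geometrically connected.
The class of $T_{\cN}$ on it is the constant $\chi(g)$, by
(\ref{tau.prop}.3) and (\ref{cft.lem}). By the definition of $\theta$,
its geometric sections induce the invariant sections of $T$ on
$\prod M_1(x_j)$. So Frobenius acts on the latter by $\chi(g)$.\qed

\section{Proof of the main theorems}

For a one-cycle $\alpha$, define $\deg_B\alpha$ by
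$f_*\alpha=(\deg_B\alpha)[B]$. An integral curve is {\it horizontal} if
this number is positive, and {\it vertical} otherwise.

\begin{say}[Proof of (\ref{main.thm}.2)]
Let $\delta$ generate $\deg_B\ch_1(X)$. A smooth geometrically connected
base has points over all large extensions of $k$, by the Lang--Weil
estimates. So $\delta$ divides $\deg_B$ of the curves in any family over
such a base. In particular this holds for $W$ and $\cA^0$.

The same then holds for a family of connected nodal curves over any
geometrically connected base $S$. Indeed, the space $S'$ in the proof of
(\ref{tau.prop}) maps to a geometrically connected component of $\cU$.

Apply Section 3 with $C=B$, $\deg L\gg 0$ and $\chi=0$, in case (II). By
(\ref{desc.prop}) and (\ref{Q.eq}), a locally constant function
$P_{\bar k}\to\Lambda$ that is invariant under exchanges is constant.
An exchange does not alter the connected component of $\cN_{\bar k}$
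that contains the lifts to $P'$. So $P'$ maps into a single such
component, which is therefore defined over $k$. The curves in $P'$ have
$\deg_B\equiv 1\bmod\delta$. Thus $\delta=1$.\qed
\end{say}

\begin{lem}\label{deg.lem}
A character that satisfies (I) or (II) is a multiple of $\deg_B$.
\end{lem}

Proof. By (\ref{main.thm}.2) there is a horizontal curve $C_0$ with
$\deg_BC_0$ prime to $\ell$. Write $\chi(C_0)=a\deg_BC_0$. If $C_1$ is
any horizontal curve, then some component of $C_0\times_BC_1$ has a
normalization $C$ whose degree over $C_1$ is prime to $\ell$. Applying
(\ref{two.prop}) to the two projections from $C$ gives
$\chi(C_1)=a\deg_BC_1$.

Let $D$ be a vertical curve. Choose an integral surface in $X$ that
dominates $B$, contains $D$, and is regular at the generic point of $D$.
Let $H$ be sufficiently ample on its normalization. General members of
$|H+D|$ and $|H|$ have no vertical components, and such members exist
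over an extension of $k$ of degree prime to $\ell$. Hence a multiple of
$D$, prime to $\ell$, is rationally equivalent to a combination of
horizontal curves.\qed

\begin{say}[Proof of (\ref{main.thm}.1)]
Since $\cA$ and $\cH$ are proper, the homomorphism
$\chi\mapsto(\tau_{\cA},\tau_{\cH})$ has a finite target. Its kernel is
finite by (\ref{deg.lem}). Thus $\ch_1(X)/\ell$ is finite for every prime
$\ell$, and so $\ch_1(X)/N$ is finite for every $N>0$.

It remains to find an $N$ such that $N\ch_1(X)$ is finitely generated.
The fibers of $f$ are rationally chain connected, so over any
algebraically closed field $\ch_0(X)$ is supported on a fixed horizontal
curve $C_0$. The decomposition of the diagonal \cite{bs} gives
$$
N[\Delta_X]=Z_1+Z_2
$$
for some $N>0$, where $Z_1$ is supported on $X\times C_0$ and $Z_2$ on
$D\times X$ for a divisor $D$. Let $j:\tilde D\to X$ be a smooth
projective alteration of $D$ \cite{dj}. After increasing $N$, the cycle
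$Z_2$ comes from $\tilde D\times X$. Then, for $\alpha\in\ch_1(X)$, the
class $N\alpha$ is a multiple of $[C_0]$ plus the image of
$j^*\alpha\in\ch_0(\tilde D)$ under a fixed correspondence. The group
$\ch_0(\tilde D)$ is finitely generated by \cite{ks}.

Therefore $\ch_1(X)$ is finitely generated, and so is its quotient
$\ch_0(X_K)$. The subgroup $A_0(X_K)$ is torsion, hence finite.\qed
\end{say}

\begin{say}[Proof of (\ref{main.thm}.3)]
Let $\chi$ be a character that vanishes on vertical curves. We claim that
it satisfies (I). By (\ref{tails.say}), $\tau_{\cL}$ comes from a class
on $X$. By Chebotarev's theorem, it is enough to show that $\tau_{\cL}$
vanishes on $M_1(x)$ for every closed point $x$ of a smooth SRC fiber
$X_b$.

Apply (\ref{teeth.lem}) to $X_b$. Attach many ordered teeth in $X_b$ to
the lines through $x$, so that they become unobstructed as maps to $X_b$.
The space of these combs is smooth over $M_1(x)$ with geometrically
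irreducible fibers. The combs and the teeth both come from smooth bases
of curves in $X_b$, on which $\chi$ vanishes, so their classes are zero.
The claim follows from (\ref{tau.prop}.3) and (\ref{descent}.1).

By (\ref{deg.lem}), every homomorphism $\ch_0(X_K)\to\Z/\ell$ is a
multiple of the degree. Since $\ch_0(X_K)\cong\Z\oplus A_0(X_K)$, we get
$A_0(X_K)/\ell=0$ for every $\ell$. As $A_0(X_K)$ is finite, it is
zero.\qed
\end{say}

\begin{say}[Proof of (\ref{abs.thm})]
Set $X=Y\times\PP^1$ and $B=\PP^1$. Then $\ch_1(Y)$ is a quotient of
$\ch_1(X)$, so it is finitely generated.

Assume that $\iota\geq 4$, and view a homomorphism
$\chi:\ch_1(Y)\to\Lambda$ as a character of $X$. By (\ref{lef.lem}),
$H^1(X_{\bar k},\Lambda)=0$. So $\tau_{\cL}$ is a constant
$a\in\Lambda$, by (\ref{tails.say}). Let $\deg$ denote the degree in
$\PP^n$. Then $\chi-a\deg$ satisfies (I), hence it is a multiple of
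$\deg_B$. It vanishes on $z\times\PP^1$, where $z$ is a zero cycle of
degree 1 on $Y$, so it is zero.

Thus, for every $\ell$, every homomorphism $\ch_1(Y)\to\Z/\ell$ is a
multiple of $\deg$. Since $\ch_1(Y)$ is finitely generated of positive
rank, $\deg:\ch_1(Y)\to\Z$ is an isomorphism.\qed
\end{say}

\begin{thebibliography}{99}

\bibitem{ao} D. Abramovich and F. Oort, \emph{Stable maps and Hurwitz
schemes in mixed characteristics}, Contemp. Math. \textbf{276} (2001),
89--100.

\bibitem{bloch} S. Bloch, \emph{On the Chow groups of certain rational
surfaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981), 41--59.

\bibitem{bs} S. Bloch and V. Srinivas, \emph{Remarks on correspondences
and algebraic cycles}, Amer. J. Math. \textbf{105} (1983), 1235--1253.

\bibitem{ct} J.-L. Colliot-Th\'el\`ene, \emph{Hilbert's Theorem 90 for
$K_2$, with application to the Chow groups of rational surfaces},
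Invent. Math. \textbf{71} (1983), 1--20.

\bibitem{ctsd} J.-L. Colliot-Th\'el\`ene and P. Swinnerton-Dyer,
\emph{Zero-cycles and rational points on some surfaces over a global
function field}, Acta Arith. \textbf{155} (2012), 63--70.

\bibitem{dm} O. Debarre and L. Manivel, \emph{Sur la vari\'et\'e des
espaces lin\'eaires contenus dans une intersection compl\`ete}, Math.
Ann. \textbf{312} (1998), 549--574.

\bibitem{giv} A. Givental, \emph{Equivariant Gromov--Witten invariants},
Internat. Math. Res. Notices (1996), 613--663.

\bibitem{ghs} T. Graber, J. Harris and J. Starr, \emph{Families of
rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003),
57--67.

\bibitem{dj} A. J. de Jong, \emph{Smoothness, semi-stability and
alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem{jou} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et
applications}, Progr. Math. \textbf{42}, Birkh\"auser, 1983.

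\bibitem{kahn} B. Kahn, \emph{Algebraic $K$-theory, algebraic cycles and
arithmetic geometry}, Handbook of $K$-theory, Springer, 2005, 351--428.

\bibitem{ks} K. Kato and S. Saito, \emph{Unramified class field theory of
arithmetical surfaces}, Ann. of Math. \textbf{118} (1983), 241--275.

\bibitem{kesc} M. Kerz and A. Schmidt, \emph{Covering data and higher
dimensional global class field theory}, J. Number Theory \textbf{129}
(2009), 2569--2599.

\bibitem{kol99} J. Koll\'ar, \emph{Rationally connected varieties over
local fields}, Ann. of Math. \textbf{150} (1999), 357--367.

\bibitem{kol04} J. Koll\'ar, \emph{Specialization of zero cycles}, Publ.
Res. Inst. Math. Sci. \textbf{40} (2004), 689--708.

\bibitem{kt} J. Koll\'ar and Z. Tian, \emph{Stable maps of curves and
algebraic equivalence of 1-cycles}, Duke Math. J. \textbf{174} (2025).

\bibitem{lang} S. Lang, \emph{On quasi algebraic closure}, Ann. of Math.
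\textbf{55} (1952), 373--390.

\bibitem{lyu} G. Lyubeznik, \emph{\'Etale cohomological dimension of
algebraic varieties}, Ann. of Math. \textbf{137} (1993), 71--128.

\bibitem{olsson} M. Olsson, \emph{On proper coverings of Artin stacks},
Adv. Math. \textbf{198} (2005), 93--106.

\bibitem{pr} M. Popa and M. Roth, \emph{Stable maps and Quot schemes},
Invent. Math. \textbf{152} (2003), 625--663.

\bibitem{rom} M. Romagny, \emph{Composantes connexes et irr\'eductibles
en familles}, Manuscripta Math. \textbf{136} (2011), 1--32.

\bibitem{stz} J. Starr, Z. Tian and R. Zong, \emph{Weak approximation for
Fano complete intersections in positive characteristic}, Ann. Inst.
Fourier \textbf{72} (2022), 1503--1534.

\bibitem{tx} Z. Tian and Z. Xu, \emph{Integral Tate conjecture for
one-cycles and local-global principle for rationally connected
varieties}, arXiv:2612.03876.

\bibitem{tz} Z. Tian and H. R. Zong, \emph{One-cycles on rationally
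connected varieties}, Compos. Math. \textbf{150} (2014), 396--408.

\bibitem{wiesend} G. Wiesend, \emph{Class field theory for arithmetic
schemes}, Math. Z. \textbf{256} (2007), 717--729.

\end{thebibliography}

\end{document}
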